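\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsthm,amsmath,amssymb,mathtools,booktabs,enumitem}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\bbH{\mathbb{H}}
\def\bbD{\mathbb{D}}
\def\bbK{\mathbb{K}}
\def\bbM{\mathbb{M}}
\def\calT{\mathcal{T}}
\def\calN{\mathcal{N}}
\def\calA{\mathcal{A}}
\def\sC{\mathsf{C}}
\def\sV{\mathsf{V}}
\def\sB{\mathsf{B}}
\def\Exp{\mathsf{Exp}}
\def\tr{\mathrm{tr}}
\def\dist{\mathrm{dist}}
\def\diff{\mathrm{d}}
\def\eps{\varepsilon}

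\title{An Asymptotic Efficiency Theory for\\ Singular Models and Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Classical efficiency theory gives the smallest asymptotic risk, constant included, for a differentiable parameter of a regular model. We develop such a theory in the presence of arbitrary analytic singularities. The model may be non-identifiable and its Fisher information degenerate. The parameter of interest may be non-differentiable and take values in a manifold or a subanalytic metric space. We prove that the normalized minimax risk always converges to a positive constant, determined by Gaussian limit problems. For manifold-valued parameters and squared loss, a least favorable limit problem exists, and the constant is the sum of a Cram\'er--Rao term and the Bayes risk of a proper prior. It follows that maximum likelihood is asymptotically inefficient whenever the optimal rate is slower than $n^{-1/2}$. As applications, we obtain the sharp nonparametric efficiency bound for smeary Fr\'echet means, show that a one-step correction beats the sample Fr\'echet mean, and identify the exact minimax constant for finite Gaussian location mixtures.
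\end{abstract}

\begin{IEEEkeywords}
Asymptotic Efficiency Theory, Singular Models, Least Favorable Priors, Subanalytic Geometry, Fr\'echet Mean, Smeariness, Finite Mixtures
\end{IEEEkeywords}

\section{Introduction}

\IEEEPARstart{T}{he} efficiency theory of H\'ajek and Le Cam \cite{hajek1970,hajek1972,lecam1986,vdv1998} settles three matters for a regular estimation problem. It gives the exact asymptotic risk of the best estimator, it identifies the local subproblem responsible for that risk, and it shows that maximum likelihood attains it. Sun, Lin, and Liu \cite{sun2025} recently carried this theory over to differentiable parameters with values in a Riemannian manifold.

Many familiar problems are singular. Mixtures, factor models, latent class models, and neural networks have degenerate Fisher information. A Fr\'echet mean is not differentiable when the Hessian of the Fr\'echet function vanishes. The optimal rate can then be slower than $n^{-1/2}$, and the usual lower bound methods lose the constant. The concluding section of \cite{sun2025} poses a general efficiency theory for singular problems as an open problem, even for linear parameter spaces. We take up that problem in the following form:
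\begin{quote}
\emph{Does a singular problem have an exact efficiency bound? If so, what determines it, and does maximum likelihood attain it?}
\end{quote}
We answer these questions for compact real-analytic models with positive densities, with no assumption on the type of singularity.

\subsection{Statistical Motivations}

\subsubsection{Smeary Fr\'echet means}
On circles and spheres there are distributions whose sample Fr\'echet mean converges at rate $n^{-1/6}$ \cite{hotz2015,eltzner2019}. In dimension one, the local problem is to estimate $y^{1/3}$ from $Y\sim\calN(y,1)$, and the sample mean corresponds to the rule $Y^{1/3}$. Although $Y$ is minimax for $y$, we will see that $Y^{1/3}$ is not minimax for $y^{1/3}$.

\subsubsection{Hardest subproblems that move with the sample size}
The minimax rate for a mixing distribution with $k$ atoms is $n^{-1/(4k-2)}$ \cite{heinrich2018,wu2020}. For $k\geq2$, it comes from pairs of distributions at Hellinger distance of order $n^{-1/2}$ from each other but much farther from their common limit. An analysis in $n^{-1/2}$-neighborhoods of a fixed distribution therefore misses even the rate. A general theory has to follow every moving sequence of base points.

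\subsection{Related Literature}

Reducing a problem to its hardest subproblems goes back to Stein \cite{stein1956}. Donoho and Liu \cite{donoho1991} related minimax rates to the Hellinger modulus of continuity. Localization by a pilot estimator, and Gaussian approximation under dimensionality restrictions, are due to Le Cam \cite{lecam1973,lecam1985,lecam1986}. These tools do not by themselves show that a normalized minimax risk converges, or that a hardest subproblem exists.

For singular models, much is known about likelihood ratios and model selection \cite{chernoff1954,rotnitzky2000,drton2009,evans2020} and about Bayesian prediction \cite{watanabe2009}. For non-differentiable parameters, Hirano and Porter \cite{hirano2012} showed that regular estimators do not exist, and Song \cite{song2014} studied local minimax estimation of certain nonsmooth transforms of a regular parameter. Takatsu and Kuchibhotla \cite{takatsu2024} gave general lower bounds that recover the sharp constant in regular problems.

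Two recent papers are closest to ours in aim. Yang and Wu \cite{yangwu2026} find exact global minimax risks near nonidentification under conditions on profiled jets of the model. Yang and Yuan \cite{yangyuan2026} find sharp local minimax risks in linear stochastic optimization and study when sample average approximation is suboptimal. For finite mixtures, minimax rates appear in \cite{heinrich2018,wu2020} and weak limits in \cite{le2026}. A lower bound for Fr\'echet means near non-uniqueness is given in \cite{hundrieser2024}. We know of no earlier result that gives exact constants, least favorable problems, or the inefficiency of maximum likelihood for general analytic singularities.

\subsection{Main Contributions and Organization}

Table~\ref{tab:summary} compares the regular theory with the one developed here.

\begin{table}[h]
\centering
\caption{Regular and singular efficiency theory for a manifold-valued parameter under squared loss.}
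\label{tab:summary}
\begin{tabular}{l|l|l}
\toprule
 & regular problems & singular problems\\
\midrule
rate & $n^{-1/2}$ & $n^{-\alpha}$ with $0<\alpha\leq1/2$\\
local parameter set & a linear space & a tangent problem (Definition~\ref{def:tangent})\\
efficiency bound & Cram\'er--Rao & Cram\'er--Rao plus a proper Bayes risk\\
optimal limit rule & linear & linear plus a posterior mean\\
maximum likelihood & efficient & inefficient whenever $\alpha<1/2$\\
\bottomrule
\end{tabular}
\end{table}

\begin{itemize}
\item The normalized minimax risk converges, and its limit is the supremum of the values of Gaussian problems with finitely many parameter points (Theorem~\ref{thm:minimax}).
\item On parameter manifolds, a least favorable Gaussian problem exists. It splits into a linear problem and a Bayes problem with a proper prior (Theorem~\ref{thm:split}). This is our main structural result.
\item When the rate is slower than $n^{-1/2}$, every Fisher-consistent estimator, including maximum likelihood, misses the bound (Theorem~\ref{thm:mle}).
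\item We identify the bound for smeary Fr\'echet means (Theorem~\ref{thm:smeary}) and for finite mixtures (Theorem~\ref{thm:mixture}).
\end{itemize}

Section~\ref{sec:background} collects background. Section~\ref{sec:theory} states the general theory, Section~\ref{sec:applications} applies it, and Section~\ref{sec:discussion} discusses its limits. Proofs are in the Appendix.

\section{Geometric Background and Notation}
\label{sec:background}

\subsection{Concepts Related to Subanalytic Sets}

``Subanalytic'' always means globally subanalytic, and a map is subanalytic if its graph is. The class contains all semialgebraic sets and maps. It also contains the restriction of any real-analytic function to a compact subanalytic subset of its domain. We use three standard facts \cite{vdd1996}.
\begin{enumerate}[label=(S\arabic*)]
\item The class is closed under Boolean operations, products, and projections. In particular, suprema and infima over subanalytic families are subanalytic.
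\item The fibers of a subanalytic set have a uniformly bounded number of connected components. Thus a subanalytic subset of $\R$ that is unbounded above contains a half-line. Any two points of a compact connected subanalytic set are joined in it by a path of finite length.
\item A positive subanalytic function on $(0,1)$ is asymptotic to $ct^\gamma$ as $t\downarrow0$, for some $c>0$ and rational $\gamma$.
\end{enumerate}

\subsection{Notation}

We observe $n$ i.i.d.\ draws from $\P_\theta$, with empirical measure $\P_n$. The law $\P_\theta$ has density $p_\theta$ with respect to a $\sigma$-finite measure $\lambda$, and $\bbH=L^2(\lambda)$ is separable with norm $\|\cdot\|$. We put $r_\theta=\sqrt{p_\theta}$ and $h(\theta,\theta')=\|r_\theta-r_{\theta'}\|$. Euclidean norms and the norm of the sequence space $l_2$ are written $|\cdot|$. For $y\in\bbH$, let
\[
Z_{n,\theta}(y)=\sqrt n\,(\P_n-\P_\theta)(y/r_\theta).
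\]
Under $\P_\theta$ this has mean zero and variance at most $\|y\|^2$.

We write $Z$ for the centered Gaussian process on $\bbH$ with $\E Z(y)Z(y')=\langle y,y'\rangle$. Observing $Y=x+Z$ means observing $Y(y)=\langle x,y\rangle+Z(y)$ for all $y$. The likelihood ratio of $x$ to $0$ is $\exp\{Y(x)-\|x\|^2/2\}$.

Closed sets converge, $S_j\to S$, if every point of $S$ is a limit of points $s_j\in S_j$ and every cluster point of a sequence $s_j\in S_j$ lies in $S$. Estimators may be randomized. We freely use Le Cam's lemmas \cite{vdv1998} and the minimax theorem for finite parameter sets \cite{lecam1986}.

\section{Efficiency Theory for Analytic Models}
\label{sec:theory}

\subsection{Analytic Models and Subanalytic Parameters}

\begin{assumption}
\label{as:model}
The set $\Theta\subset\R^p$ is compact and subanalytic, and $\theta\mapsto p_\theta$ is continuous at every sample point. For each $\theta_0\in\Theta$ there are an open set $U\supset\{\theta\in\Theta:\P_\theta=\P_{\theta_0}\}$ and a measurable function $w>0$ such that $p_\theta\geq w$ for $\theta\in U\cap\Theta$, and $\theta\mapsto p_\theta/\sqrt w$ extends to a real-analytic map $U\to\bbH$.
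\end{assumption}

\begin{assumption}
\label{as:parameter}
The set $\Psi$ is compact and subanalytic, with a continuous subanalytic metric $d$. The parameter $\psi:\Theta\to\Psi$ is continuous and subanalytic, and is nonconstant on some connected component of $\Theta$. It is identifiable: $\P_\theta=\P_{\theta'}$ implies $\psi(\theta)=\psi(\theta')$.
\end{assumption}

We do not assume that $\theta$ is identifiable, that $\Theta$ is smooth, or that $\psi$ is differentiable. Nothing is assumed about the rank of the Fisher information.

\begin{example}
Assumption~\ref{as:model} holds for the following models, over any compact subanalytic parameter set.
\begin{itemize}
\item Models on a finite sample space with positive analytic cell probabilities, such as latent class models. Take $w$ constant.
\item Gaussian models with analytic mean and analytic positive definite covariance, such as factor and graphical models. Take for $w$ a small multiple of a slightly narrower Gaussian density.
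\item Finite Gaussian location mixtures. Take $w=\inf_\theta p_\theta$.
\item Regression with standard Gaussian noise, bounded inputs of known law, and a jointly analytic regression function, such as a $\tanh$ network. Again take $w=\inf_\theta p_\theta$.
\end{itemize}
\end{example}

The following lemma takes the place of differentiability in quadratic mean.

\begin{lemma}
\label{lem:secant}
Under Assumptions~\ref{as:model} and~\ref{as:parameter}, the following hold.
\begin{enumerate}[label=(\roman*)]
\item For each $\eps>0$ there is a subanalytic map $u_\eps$ from $\Theta^2$ to a finite-dimensional subspace of $\bbH$ such that
$\|u_\eps(\theta,\theta')-(r_{\theta'}-r_\theta)\|\leq\eps\,h(\theta,\theta')$ for all $\theta,\theta'$.
\item The closure $\bbD$ of $\{(r_{\theta'}-r_\theta)/h(\theta,\theta'):h(\theta,\theta')>0\}$ is compact.
\item There are a bounded measurable function $f$ with values in some $\R^N$ and a constant $K$ such that $h(\theta,\theta')\leq|\P_\theta f-\P_{\theta'}f|\leq Kh(\theta,\theta')$.
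\item There is a rational $\gamma\in(0,1]$ such that $\sup\{d(\psi(\theta),\psi(\theta')):h(\theta,\theta')\leq t\}\asymp t^\gamma$ as $t\downarrow0$.
\end{enumerate}
\end{lemma}

Part (iv) is a \L{}ojasiewicz inequality. Throughout we put $\alpha=\gamma/2$. That $n^{-\alpha}$ is the optimal rate is what \cite{donoho1991} leads one to expect. Our concern is the constant.

\subsection{The Asymptotic Minimax Theorem}

Fix an integer $\ell\geq1$ and let
\[
R_n=\inf_{T_n}\sup_{\theta\in\Theta}\E_\theta\,d(T_n,\psi(\theta))^\ell .
\]

\begin{definition}
\label{def:finite}
Let $k\geq1$ and $\theta_{n,1},\dots,\theta_{n,k}\in\Theta$. Suppose that, along some subsequence of sample sizes, the limits
\begin{equation}
\label{eq:finite}
x_i=\lim 2\sqrt n\,(r_{\theta_{n,i}}-r_{\theta_{n,1}}),\qquad
\varphi(\beta)=\lim\ \min_{a\in\Psi}\sum_{i=1}^k\beta_i\{n^\alpha d(a,\psi(\theta_{n,i}))\}^\ell
\end{equation}
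exist for all $i\leq k$ and $\beta\in[0,\infty)^k$. We call $(x_1,\dots,x_k,\varphi)$ a \emph{finite limit problem}. Its \emph{value} is the maximum, over probability vectors $\pi$, of
\begin{equation}
\label{eq:value}
\E\,\varphi\Big(\big(\pi_i\,e^{Z(x_i)-\|x_i\|^2/2}\big)_{i\leq k}\Big).
\end{equation}
\end{definition}

The quantity \eqref{eq:value} is the Bayes risk of $\pi$ in the experiment $Y=x_i+Z$, with the loss encoded by $\varphi$.

\begin{theorem}
\label{thm:minimax}
Under Assumptions~\ref{as:model} and~\ref{as:parameter}, let $\sC$ be the supremum of the values of all finite limit problems. Then $0<\sC<\infty$ and
\[
\lim_{n\to\infty}n^{\ell\alpha}R_n=\sC .
\]
\end{theorem}

The proof is in Appendix~\ref{app:minimax}. It constructs an estimator whose normalized risk is eventually at most $\sC+\eps$. A small fraction of the sample selects finitely many parameter points, their number bounded in $n$. The rest of the sample is passed to the minimax rule for those points.

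\begin{remark}
The theorem also gives local bounds. The intersection of $\Theta$ with a closed ball satisfies the same assumptions, provided that $\psi$ is nonconstant on one of its components.
\end{remark}

\subsection{The Least Favorable Problem on Parameter Manifolds}

For the rest of this section, $\ell=2$ and $(\Psi,d)$ is a compact real-analytic Riemannian manifold. We also allow a closed ball in a complete such manifold, for instance a Euclidean ball, that contains $\psi(\Theta)$ in its interior. The Riemannian distance is subanalytic \cite{tamm1981}. We embed the manifold analytically and isometrically in some $\R^q$ \cite{nash1966,greene1971}. The constant $\sC$ does not depend on the embedding.

\begin{definition}
\label{def:tangent}
For $\tau\geq1$ and $\theta\in\Theta$, let
\[
S_{\tau,\theta}=\big\{\big(2\sqrt\tau\,(r_{\theta'}-r_\theta),\ \tau^\alpha(\psi(\theta')-\psi(\theta))\big):\theta'\in\Theta\big\}\subset\bbH\times\R^q .
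\]
A \emph{tangent problem} is a limit $S$ of sets $S_{\tau_j,\theta_j}$ with $\tau_j\to\infty$. In it, a point $(x,b)\in S$ is unknown, and $b$ is to be estimated from $Y=x+Z$ under squared loss. We write $\sV(S)$ for the minimax risk. For a prior $\pi$, we write $\delta_\pi(Y)$ for the posterior mean of $b$ and $\sB(\pi)$ for the Bayes risk.
\end{definition}

A tangent problem need not be a cone, and it may span an infinite-dimensional space. It is usually unbounded, so nearly least favorable priors can spread out to infinity. The next theorem shows that a hardest problem can always be found in which such spreading is confined to a linear space of exact symmetries.

\begin{theorem}
\label{thm:split}
Under Assumptions~\ref{as:model} and~\ref{as:parameter}, $\sC$ is the maximum of $\sV$ over all tangent problems. Moreover, there are a tangent problem $S$, a finite-dimensional subspace $E\subset\bbH$, a linear map $A:E\to\R^q$, and a probability measure $\pi$ on $S^\perp=S\cap(E^\perp\times\R^q)$ such that
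\begin{equation}
\label{eq:split}
S=\{(e,Ae):e\in E\}+S^\perp,\qquad \sC=\sV(S)=\tr(AA^*)+\sB(\pi).
\end{equation}
If $\alpha<1/2$, then $A=0$, and $\sC$ is the Bayes risk of the proper prior $\pi$.
\end{theorem}

The proof is in Appendix~\ref{app:split}. It combines the concentration--compactness alternative of Lions \cite{lions1984} with an induction on symmetries in the style of Federer \cite{federer1970}. The way a symmetry is extracted is related to a construction of Peterzil and Steinhorn \cite{peterzil1999}.

\begin{remark}
Let $Y_E$ be the projection of $Y$ on $E$. A minimax rule for $S^\perp$ is Bayes for $\pi$, so it equals $\delta_\pi$. Hence $AY_E+\delta_\pi(Y)$ is minimax for $S$. Its error law is the convolution of $\calN(0,AA^*)$ with the error law of a posterior mean.
\end{remark}

\begin{remark}
Suppose that $\Theta$ is a compact analytic manifold, $\theta$ is identifiable, the Fisher information $\mathbb G_\theta$ is nonsingular, and $\psi$ is analytic. Then every tangent problem is a linear space, and $\sC=\max_\theta\tr\{\dot\psi(\theta)\mathbb G_\theta^{-1}\dot\psi(\theta)^*\}$. This is the largest trace of the bound in \cite{sun2025}.
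\end{remark}

\subsection{The Inefficiency of Maximum Likelihood}

Fisher consistency asks that an estimator return the truth when the empirical measure agrees with the true law. We use the following quantitative version.

\begin{definition}
\label{def:fisher}
An estimator sequence $T_n$ is \emph{Fisher-consistent} if, for each $\theta_0$, there are $y_1,y_2,\ldots\in\bbH$ with $\sum_i\|y_i\|^2<\infty$ and the following property. Whenever $h(\theta_n,\theta_0)\to0$,
\[
n^\alpha d(T_n,\psi(\theta_n))\leq\Big\{\sum_iZ_{n,\theta_n}(y_i)^2\Big\}^{\alpha}+o_{\P_{\theta_n}}(1).
\]
\end{definition}

Such estimators converge at the optimal rate. One example is the moment estimator $\psi(\tilde\theta_n)$, where $\tilde\theta_n$ minimizes $|\P_nf-\P_\theta f|$ for $f$ as in Lemma~\ref{lem:secant}(iii). In that case $y_i$ is a multiple of $f_ir_{\theta_0}$.

\begin{proposition}
\label{prop:mle}
Under Assumptions~\ref{as:model} and~\ref{as:parameter}, $\psi(\hat\theta_n)$ is Fisher-consistent for every maximum likelihood estimator $\hat\theta_n$.
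\end{proposition}

\begin{theorem}
\label{thm:mle}
Suppose that $\sB(\pi)>0$ in \eqref{eq:split}, as is always the case when $\alpha<1/2$. Then every Fisher-consistent estimator sequence, and in particular maximum likelihood, satisfies
\[
\liminf_{n\to\infty}\ n^{2\alpha}\sup_{\theta\in\Theta}\E_\theta\,d(T_n,\psi(\theta))^2>\sC .
\]
\end{theorem}

Thus maximum likelihood can be efficient only when the rate is $n^{-1/2}$ and the bound is a pure Cram\'er--Rao term. The reason is that an efficient estimator must imitate $\delta_\pi$, and a nonconstant posterior mean cannot return the truth on noiseless data. Both results are proved in Appendix~\ref{app:mle}.

\section{Applications}
\label{sec:applications}

\subsection{Nonparametric Efficiency Bound for Smeary Fr\'echet Means}

Let $\bbM$ be a compact connected smooth Riemannian manifold of dimension $q$. For a Borel probability measure $\P$ on $\bbM$, let $F_\P(\mu)=\frac12\P\,d^2(\mu,\cdot)$, and let $\mu(\P)$ be any minimizer. The sample mean is a measurable choice $\hat\mu_n=\mu(\P_n)$. We identify tangent spaces with $\R^q$ through orthonormal frames.

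\begin{assumption}
\label{as:smeary}
The law $\P_0$ has a unique mean $\mu_0$ and gives no mass to its cut locus. The covariance $\Gamma$ of $\Exp_{\mu_0}^{-1}X$ is nonsingular. As $v\to0$,
\[
F_{\P_0}(\Exp_{\mu_0}v)=F_{\P_0}(\mu_0)+\Phi(v)+o(|v|^\kappa),
\]
where $\Phi$ is a homogeneous polynomial of degree $\kappa\geq4$ whose Hessian is positive definite away from the origin.
\end{assumption}

We call such a pair $(\Phi,\Gamma)$ a \emph{shape}. The spherical examples of \cite{eltzner2019} have $\Phi(v)=c|v|^4$. Put $\alpha=1/(2\kappa-2)$ and $g=(\nabla\Phi)^{-1}$, and define
\[
\sV(\Phi,\Gamma)=\inf_\delta\sup_{y\in\R^q}\E|\delta(Y)-g(y)|^2,\qquad Y\sim\calN(y,\Gamma).
\]
The local asymptotic risk of an estimator sequence at $\P_0$ is
\[
\mathcal R(T)=\lim_{\rho\to\infty}\limsup_{n\to\infty}\ \sup_{\P:\,h(\P,\P_0)\leq\rho/\sqrt n}n^{2\alpha}\,\E_\P\,d^2(T_n,\mu(\P)).
\]
The supremum runs over all probability measures in the Hellinger ball.

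We improve on $\hat\mu_n$ without knowing $\P_0$ as follows. Fit a polynomial of degree $\kappa$, by least squares on the unit ball, to
\begin{equation}
\label{eq:fit}
u\mapsto n^{\kappa\alpha}\big\{F_{\P_n}(\Exp_{\hat\mu_n}(n^{-\alpha}u))-F_{\P_n}(\hat\mu_n)\big\}.
\end{equation}
Let $\hat\Phi$ be the part of degree $\kappa$. Let $\hat u$ be a vector for which $\langle\hat u,\nabla\hat\Phi\rangle$ is closest, again in least squares, to the part of degree $\kappa-1$. Let $\hat\Gamma$ be the empirical covariance of the vectors $\Exp^{-1}_{\hat\mu_n}X_i$, using any shortest preimage. Given a correction function $c$, set
\begin{equation}
\label{eq:onestep}
\tilde\mu_n=\Exp_{\hat\mu_n}\big\{n^{-\alpha}c\big(\hat\Phi,\hat\Gamma,\nabla\hat\Phi(\hat u)\big)\big\}.
\end{equation}

\begin{theorem}
\label{thm:smeary}
Under Assumption~\ref{as:smeary}, the following hold.
\begin{enumerate}[label=(\roman*)]
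\item Every estimator sequence satisfies $\mathcal R(T)\geq\sV(\Phi,\Gamma)>0$.
\item The sample Fr\'echet mean is inefficient:
$\mathcal R(\hat\mu)=\sup_y\E|g(Y)-g(y)|^2>\sV(\Phi,\Gamma)$.
\item Let $\eps>0$, and let $\calA$ be a compact, orthogonally invariant set of shapes of degree $\kappa$. There is a bounded continuous function $c$, depending only on $\eps$ and $\calA$, such that $\mathcal R(\tilde\mu)\leq\sV(\Phi,\Gamma)+\eps$ at every $\P_0$ whose shape lies in $\calA$.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:smeary}. The discussion in \cite{sun2025} notes that available lower bounds do not match the smeary central limit theorem. Parts (ii) and (iii) show that no valid lower bound for this risk can match it.

\subsection{Efficiency Bound for Finite Gaussian Mixtures}

Let $k\geq2$, and let the observations follow $\nu*\calN(0,1)$, where $\nu$ is a probability measure on $[-1,1]$ with at most $k$ atoms. Estimators take values in the same class, and the loss is the Wasserstein distance $W_1$. Write $m_l(\nu)$ for the $l$th moment of $\nu$, and $\phi_k$ for the density of $\calN(0,(2k-1)!)$.

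\begin{theorem}
\label{thm:mixture}
The minimax risk equals $(\sC_k+o(1))\,n^{-1/(4k-2)}$, where
\begin{equation}
\label{eq:mixture}
\sC_k=\sup\int_\R\ \inf_a\sum_i\pi_i\,W_1(a,\nu_i)\,\phi_k\big(y-m_{2k-1}(\nu_i)\big)\,\diff y\ \in(0,\infty).
\end{equation}
The supremum is over probability vectors $\pi$ and finite families $(\nu_i)$ of $k$-atomic laws on $\R$ that share their first $2k-2$ moments. The infimum is over laws $a$ on $\R$ with at most $k$ atoms.
\end{theorem}

The proof is in Appendix~\ref{app:mixture}. The rate is due to \cite{heinrich2018,wu2020}, and the constant is what is new. In the hardest subproblems, the whole sample reduces to one normal observation of the moment of order $2k-1$.

\section{Discussions}
\label{sec:discussion}

Of the three conclusions of regular efficiency theory, two survive analytic singularities: there is an exact bound, and on parameter manifolds a least favorable problem accounts for it. The third, efficiency of maximum likelihood, fails whenever the singularity slows the rate.

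The theory has limits. The constants are values of Gaussian decision problems. We do not give closed forms for them, and we make no claim about the cost of computing the optimal rules. The positivity in Assumption~\ref{as:model} excludes moving supports and vanishing cell probabilities, where Poisson limits appear. The only infinite-dimensional model treated here is that of Theorem~\ref{thm:smeary}. Singular parameters of general semiparametric models remain open.

\appendices

\section{Proof of Lemma~\ref{lem:secant} and Auxiliary Results}
\label{app:aux}

\subsection{Secants of an Analytic Model}

Fix $\theta_0$, and take $U$ and $w$ from Assumption~\ref{as:model}. Let $\Theta_0\subset U$ be a compact neighborhood in $\Theta$ of $\{\theta:\P_\theta=\P_{\theta_0}\}$. By compactness, $\Theta_0$ contains a Hellinger ball around $\theta_0$. Put $a_\theta=p_\theta/\sqrt w$. The use of Noetherianity below is familiar from the theory of Bautin ideals \cite{francoise1997}.

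\begin{lemma}
\label{lem:ellipsoid}
There is $\mathsf c=(c_i)$ with $\sum_i\|c_i\|^2<\infty$ such that, for all $\theta,\theta'\in\Theta_0$,
\[
a_{\theta'}-a_\theta=\langle\mathsf c,z\rangle\quad\text{for some }z\in l_2\text{ with }|z|\leq\|a_{\theta'}-a_\theta\|.
\]
The identity holds pointwise outside one fixed $\lambda$-null set.
\end{lemma}

\begin{proof}
By compactness it suffices to work near one point of $\Theta_0^2$, and then to concatenate finitely many sequences. Take that point as the origin for $\zeta=(\theta,\theta')$. For a small $\rho>0$,
\[
F(\zeta):=a_{\theta'}-a_\theta=\sum_\nu c_\nu(\zeta/\rho)^\nu,\qquad\sum_\nu\|c_\nu\|<\infty,
\]
where $\nu$ runs over multi-indices. Define $J:l_2\to\bbH$ by $Jz=\sum_\nu z_\nu c_\nu$. Let $G(\zeta)$ be the orthogonal projection of $((\zeta/\rho)^\nu)_\nu$ on $W=(\ker J)^\perp$. Then $G$ is analytic and $F=JG$.

The ring of convergent power series is Noetherian. Hence the ideal generated by the germs $\langle v,G\rangle$, $v\in W$, is generated by finitely many of them, say $\langle v_j,G\rangle$. Therefore the closed symmetric convex sets
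\[
\Big\{v\in W:\ |\langle v,G(\zeta)\rangle|\leq m\sum_j|\langle v_j,G(\zeta)\rangle|\text{ whenever }|\zeta|<\rho/m\Big\},\qquad m\geq2,
\]
cover $W$. By Baire's theorem, one of them contains a ball around $0$. Thus $|G|\leq K\sum_j|\langle v_j,G\rangle|$ near the origin.

The range of $J^*$ is dense in $W$. Replace each $v_j$ by a nearby vector $J^*y_j$ and absorb the error into the left side. This gives $|G|\leq2K\sum_j|\langle y_j,F\rangle|\leq K'\|F\|$. Take $\mathsf c=K'(c_\nu)$ and $z=G/K'$.

Finally, $(c_\nu)$ takes values in $W$ almost everywhere, as one sees by testing against a countable dense subset of $\ker J$. Both sides of the identity are pointwise continuous in $\zeta$, so the null set can be chosen independently of $\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:secant}]
The map $z\mapsto\langle\mathsf c,z\rangle$ is a compact operator. By Lemma~\ref{lem:ellipsoid}, the normalized differences of $a_\theta$ on $\Theta_0$ therefore lie in a compact subset $\bbD_0$ of the unit sphere. We have
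\[
r_{\theta'}-r_\theta=m_{\theta\theta'}(a_{\theta'}-a_\theta),\qquad m_{\theta\theta'}=\frac{\sqrt w}{r_\theta+r_{\theta'}}\in(0,1/2].
\]
By dominated convergence, $(\sigma,\theta,\theta')\mapsto m_{\theta\theta'}\sigma$ is continuous on $\bbD_0\times\Theta_0^2$. It never vanishes. Hence $h(\theta,\theta')\asymp\|a_{\theta'}-a_\theta\|$ on $\Theta_0^2$. In particular, $\theta\mapsto r_\theta$ is Lipschitz on $\Theta$.

(i) It suffices to construct $u_\eps$ on a small ball around each pair $(\theta_0,\theta_0')$. One then takes a finite cover and makes its members disjoint. If the two laws differ, the constant $r_{\theta_0'}-r_{\theta_0}$ works. If they agree, put $m_0=m_{\theta_0\theta_0'}$. Choose a finite-rank projection $Q$ for which $\sup_{\sigma\in\bbD_0}\|m_0\sigma-Qm_0\sigma\|$ is small. By the continuity just noted, the analytic map $Q\{m_0(a_{\theta'}-a_\theta)\}$ works on a small ball.

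(ii) By (i), $\bbD$ lies within $\eps$ of a bounded finite-dimensional set for every $\eps$.

(iii) The functions $(p_{\theta'}-p_\theta)/h(\theta,\theta')$ lie in $\{\sigma(r_\theta+r_{\theta'}):\sigma\in\bbD,\ \theta,\theta'\in\Theta\}$. This is a compact subset of $L^1(\lambda)\setminus\{0\}$, so finitely many bounded functions separate it from $0$. Rescaling them gives the lower bound. The upper bound follows from the Cauchy--Schwarz inequality.

(iv) Call the supremum $\omega(t)$. Identifiability and compactness give $\omega(t)\to0$. Join two points with different values of $\psi$ by a path of finite length, and cut the path into $O(1/t)$ pieces of Hellinger diameter at most $t$. The triangle inequality gives $\omega(t)\geq ct$ for small $t$. Replacing $h$ by $\|u_{1/2}\|\in[h/2,3h/2]$ in the definition of $\omega$ gives a subanalytic function. Now apply (S3).
\end{proof}

From now on $K$ is large enough that $d(\psi(\theta),\psi(\theta'))\leq Kh(\theta,\theta')^\gamma$ for all $\theta,\theta'$.

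\subsection{Several Useful Lemmas}

The first lemma is local asymptotic normality with a moving base point.

\begin{lemma}
\label{lem:lan}
Suppose that, along a subsequence, $r_{\theta_n}\to r_{\theta_0}$ and $x_n=2\sqrt n(r_{\theta_n'}-r_{\theta_n})\to x$. Let $\bar y$ be the projection of $y$ on $r_{\theta_0}^\perp$. Then $x=\bar x$. Under $\P_{\theta_n}$, the finite-dimensional laws of $Z_{n,\theta_n}(y)$ converge to those of $Z(\bar y)$, and
\[
\log\frac{\diff\P_{\theta_n'}^{\otimes n}}{\diff\P_{\theta_n}^{\otimes n}}=Z_{n,\theta_n}(x)-\tfrac12\|x\|^2+o_\P(1),\qquad
Z_{n,\theta_n'}(y)=Z_{n,\theta_n}(y)-\langle x,y\rangle+o_\P(1).
\]
\end{lemma}

\begin{proof}
Put $W_i=n^{-1/2}(x_n/r_{\theta_n})(X_i)$. The log-likelihood ratio is $2\sum_i\log(1+W_i/2)$. We have $n\E W_i=\sqrt n\langle x_n,r_{\theta_n}\rangle=-\|x_n\|^2/4$, which also gives $x=\bar x$, and $n\E W_i^2=\|x_n\|^2$. Since $r_{\theta_0}>0$, the Lindeberg term $\int x_n^2\,1\{|x_n|>\eps\sqrt n\,r_{\theta_n}\}\diff\lambda$ tends to zero. Hence $\max_i|W_i|\to0$ and $\sum_iW_i^2\to\|x\|^2$ in probability. A Taylor expansion gives the first formula.

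By the variance bound for $Z_{n,\theta}$, it suffices to prove the other claims for the dense set of $y=fr_{\theta_0}$ with $f$ bounded. For such $y$, $Z_{n,\theta_n}(y)=\sqrt n(\P_n-\P_{\theta_n})f+o_\P(1)$, which gives the Gaussian limit. The first formula now implies mutual contiguity, so the same representation for $\theta_n'$ also holds under $\P_{\theta_n}$. Finally, $\sqrt n(\P_{\theta_n'}-\P_{\theta_n})f\to\langle x,y\rangle$.
\end{proof}

The second lemma rules out oscillation in $n$. Call a function on $[1,\infty)\times\Theta^k$ \emph{nearly subanalytic} if it is a uniform limit of subanalytic functions.

\begin{lemma}
\label{lem:persist}
Let $f_1,f_2,\dots$ be nearly subanalytic. Suppose that $\tau_j\to\infty$ and $f_i(\tau_j,\vartheta_j)\to c_i\in\R$ for every $i$. Then there are $\vartheta_n'$, defined for all integers $n$, such that $f_i(n,\vartheta_n')\to c_i$ for every $i$.
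\end{lemma}

\begin{proof}
Fix $m$, and take subanalytic $\tilde f_i$ within $1/m$ of $f_i$. Consider the set of $\tau$ for which some $\vartheta$ satisfies $\max_{i\leq m}|\tilde f_i(\tau,\vartheta)-c_i|\leq2/m$. It is subanalytic and unbounded, so it contains a half-line. Let $m$ grow slowly with $n$.
\end{proof}

For fixed $x\in\bbH$ and $z\in\bbH\times\R^q$, the functions
\begin{equation}
\label{eq:features}
1\wedge\|2\sqrt\tau(r_{\theta'}-r_\theta)-x\|\qquad\text{and}\qquad\dist(z,S_{\tau,\theta})
\end{equation}
are nearly subanalytic. Indeed, replacing $r_{\theta'}-r_\theta$ by $u_\eps(\theta,\theta')$ makes them subanalytic. It changes them by $O(\eps)$, because only points of norm at most $\|x\|+1$, respectively $2\|z\|$, matter.

The third lemma is a form of Le Cam's localization by a pilot estimator. The action space is either $\Psi$ or $\R^q$, and the loss is $d^\ell$.

\begin{lemma}
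\label{lem:local}
Let $(\mathbb Q_s)_{s\in S}$ be an experiment with parameter of interest $b_s$. Suppose that, for a pseudometric $\Delta$ on $S$ and vectors $v_s\in\R^N$,
\[
d(b_s,b_t)\leq K\Delta(s,t)^\gamma,\qquad \mathrm{TV}(\mathbb Q_s,\mathbb Q_t)\leq\Delta(s,t)\leq|v_s-v_t|\leq K\Delta(s,t).
\]
Suppose that one also observes an independent vector $V$ with $\E_s|V-v_s|^{\ell+1}\leq K$. For each $\eps>0$ there are $\rho$ and $k$, depending only on $(\eps,K,N,\gamma,\ell)$, and a rule whose risk at every $s$ is at most
\[
\eps+\sup\{R(F):\ \#F\leq k,\ \Delta(s,t)\leq\rho\text{ for all }t\in F\}.
\]
Here $R(F)$ is the minimax risk of $(\mathbb Q_t)_{t\in F}$.
\end{lemma}

\begin{proof}
Round $V$ to the integer lattice. Choose $\tilde s$ so that $v_{\tilde s}$ is nearest to the rounded value, up to an error of $1$. Then $\tilde s$ takes countably many values, and $\Delta(\tilde s,s)\leq D:=2|V-v_s|+2\sqrt N+1$.

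Let $F\ni\tilde s$ be a maximal $\zeta$-separated subset of the ball of radius $\rho/2$ around $\tilde s$. A volume comparison gives $\#F\leq(1+K\rho/\zeta)^N$. Apply a minimax rule for $F$. We may assume that its values lie within $2K\rho^\gamma$ of $b_{\tilde s}$, since more distant actions are dominated by $b_{\tilde s}$.

On $\{D>\rho/2\}$ the loss is at most $(5KD)^\ell$, so this event contributes $O(1/\rho)$ to the risk. On its complement, $F$ lies within $\rho$ of $s$, and some $t\in F$ lies within $\zeta$ of $s$. Comparing $s$ with $t$ bounds the conditional risk by
\[
R(F)+\zeta(3K\rho^\gamma)^\ell+\ell(3K\rho^\gamma)^{\ell-1}K\zeta^\gamma .
\]
Choose $\rho$ large, and then $\zeta$ small.
\end{proof}

\section{Proof of Theorem~\ref{thm:minimax}}
\label{app:minimax}

\emph{Step 1: finite configurations.} Consider $k$ points $\theta_{n,i}$ of Hellinger diameter $O(n^{-1/2})$. Let $\varphi_n$ be the function whose limit is taken in \eqref{eq:finite}. The minimum defining it can be restricted to actions within $O(n^{-\alpha})$ of $\psi(\theta_{n,1})$. Hence the $\varphi_n$ are uniformly Lipschitz, and they vanish at $0$. By Lemma~\ref{lem:secant}(ii) and the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which $\theta_{n,1}$ converges and the limits \eqref{eq:finite} exist.

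Let $L_{n,i}$ be the likelihood ratio of $\theta_{n,i}$ to $\theta_{n,1}$. The Bayes risk of a prior $\pi$, multiplied by $n^{\ell\alpha}$, equals $\E_{\theta_{n,1}}\varphi_n((\pi_iL_{n,i})_i)$. By Lemma~\ref{lem:lan}, the $L_{n,i}$ converge jointly in law to $e^{Z(x_i)-\|x_i\|^2/2}$. They are uniformly integrable, since they and their limits have mean one. So the normalized Bayes risks converge to \eqref{eq:value}, uniformly in $\pi$. By the minimax theorem, the normalized minimax risk of the configuration converges to the value of the limit problem.

\emph{Step 2: lower bound.} Take any finite limit problem. Apply Lemma~\ref{lem:persist} to the first function in \eqref{eq:features} for each $x_i$, and to the subanalytic functions $\varphi_\tau(\beta)$ for rational $\beta$. This shows that the same problem arises along the full sequence of integers. By Step~1, $\liminf n^{\ell\alpha}R_n\geq\sC$.

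By Lemma~\ref{lem:secant}(iv), there are pairs with $h\leq n^{-1/2}$ whose parameters are at least $cn^{-\alpha}$ apart. They yield a limit problem with $\varphi(\beta)\geq(c/2)^\ell\min(\beta_1,\beta_2)$. Hence $\sC>0$.

\emph{Step 3: upper bound.} Fix $\eta\in(0,1)$ and set $n'=\lfloor(1-\eta)n\rfloor$. Apply Lemma~\ref{lem:local} with $\mathbb Q_\theta=\P_\theta^{\otimes n'}$, $\Delta=\sqrt n\,h$, the metric $n^\alpha d$, and $v_\theta=\sqrt n\,\P_\theta f$. Here $f$ comes from Lemma~\ref{lem:secant}(iii). For $V$, take $\sqrt n$ times the average of $f$ over the other $n-n'$ observations. The constants do not depend on $n$.

This shows first that $n^{\ell\alpha}R_n$ is bounded, so $\sC<\infty$. Together with Step~1 at sample size $n'$, it gives
\[
\limsup_n n^{\ell\alpha}R_n\leq\eps+(1-\eta)^{-\ell\alpha}\sC .
\]
Let $\eps$ and then $\eta$ tend to zero. \qed

\section{Proof of Theorem~\ref{thm:split}}
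\label{app:split}

\subsection{Tame Classes of Gaussian Problems}

Fix a compact symmetric subset $\bbD$ of the unit sphere of $\bbH$, and put
\[
\bbK=\{(x,b)\in\bbH\times\R^q:\ x\in[0,\infty)\bbD,\ |b|\leq K\|x\|^\gamma\}.
\]
Closed bounded subsets of $\bbK$ are compact. Fix also a finite-rank orthogonal projection $\Pi$ with $\|\Pi x\|\geq1/2$ on $\bbD$.

A \emph{Gaussian problem} is a closed set $S$ with $0\in S$ and $S-S\subset\bbK$. Gaussian problems form a compact space under set convergence. For a dense sequence $(z_i)$ in $\bbH\times\R^q$, this space is metrized by
\[
\varrho(S,S')=\sum_i2^{-i}\big(1\wedge|\dist(z_i,S)-\dist(z_i,S')|\big).
\]
If $S_j\to S$ and $S_j\ni s_j\to s$, then $S_j-s_j\to S-s$.

\begin{definition}
A nonempty closed class $\calT$ of Gaussian problems is \emph{tame} if it has the following properties.
\begin{enumerate}[label=(T\arabic*)]
\item If $S\in\calT$ and $s\in S$, then $S-s\in\calT$.
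\item The dilations $D_c(x,b)=(cx,c^\gamma b)$, $c>0$, preserve $\calT$.
\item For each $\eps>0$ there is $J(\eps)<\infty$ with the following property. Every bounded subset of every $S\in\calT$ is covered by at most $J(\eps)$ compact connected subsets of $S$, such that $\varrho(S-s,S-s')\leq\eps$ whenever $s$ and $s'$ lie in the same subset.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem:tame}
The tangent problems form a tame class. Each of them is a limit of sets $S_{n,\theta_n}$ along the full sequence of integers.
\end{lemma}

\begin{proof}
Each $S_{\tau,\theta}$ is a Gaussian problem by Lemma~\ref{lem:secant}. The class of limits is therefore nonempty and closed. If $s\in S_{\tau,\theta}$ corresponds to $\theta'$, then $S_{\tau,\theta}-s=S_{\tau,\theta'}$. Also $D_cS_{\tau,\theta}=S_{c^2\tau,\theta}$. This gives (T1) and (T2). The last assertion follows from Lemma~\ref{lem:persist} and \eqref{eq:features}.

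For (T3), approximate finitely many of the bounded functions $\dist(z_i,S_{\tau,\theta'})$ by subanalytic ones, and cut their joint range into small cubes. This partitions $[1,\infty)\times\Theta$ into finitely many subanalytic cells, on each of which $S_{\tau,\theta'}$ varies by at most $\eps$ in $\varrho$. For each cell, the sets
\[
\{\theta':\ (\tau,\theta')\text{ is in the cell},\ 2\sqrt\tau\,\|u_{1/2}(\theta,\theta')\|\leq R\}
\]
form a subanalytic family indexed by $(\tau,\theta,R)$. By (S2), their total number of components is at most some $J(\eps)$, independent of the index.

Map the closures of these components into $S_{\tau,\theta}$. The images are compact and connected, lie in $\{\|x\|\leq2R\}$, and cover $S_{\tau,\theta}\cap\{\|x\|\leq R/2\}$. They satisfy the oscillation bound in (T3). Their Hausdorff limits along a subsequence give (T3) for any tangent problem.
\end{proof}

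We need three elementary facts about a Gaussian problem $S$.

First, choose $(\tilde x,\tilde b)$ from a countable dense subset of $S$ so as to minimize $\|\Pi Y-\Pi\tilde x\|$ up to an error of $1$. Then
\begin{equation}
\label{eq:pilot}
|\tilde b-b|\leq\Lambda:=K(4\|\Pi Z\|+2).
\end{equation}
In particular, $\sV(S)\leq\E\Lambda^2$.

Second, a minimax rule exists, and $\sV(S)$ is the supremum of $\sB(\pi)$ over finitely supported priors. To see this, take minimax rules for an increasing sequence of finite sets that contain $0$ and have dense union. These rules are bounded in $L^2$ under the parameter $0$, so they have a weak limit point. The risk is convex in the rule and, by Fatou's lemma, lower semicontinuous in the rule and in the parameter. Hence the maximal risk of the limit rule is at most the supremum of the finite minimax risks. Since Bayes risks on $k$ points are continuous in the points, it also follows that $\sV$ is lower semicontinuous.

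Third, suppose that $S+L=S$ for a linear space $L$. Then $L\subset\bbK$, so $L$ is the graph of a linear map $A$ on a space $E$ of dimension at most $\operatorname{rank}\Pi$. We have $S=L+S^\perp$, and $A=0$ if $\gamma<1$. Let $\sV_c$ denote the minimax risk when the observation is $cx+Z$. Then
\begin{equation}
\label{eq:product}
\sV_c(S)=c^{-2}\tr(AA^*)+\sV_c(S^\perp),\qquad \sV_c(S)=c^{-2\gamma}\sV(D_cS).
\end{equation}
In the first identity, the upper bound comes from adding $c^{-1}AY_E$ to a minimax rule for $S^\perp$. The lower bound comes from product priors whose $E$-factor is $\calN(0,\tau I)$, with $\tau\to\infty$. The second identity is a change of units.

\subsection{Existence of a Least Favorable Problem}

\begin{proposition}
\label{prop:split}
Let $\calT$ be tame and $\sC=\sup_{\calT}\sV$. Then some $S\in\calT$ admits a decomposition \eqref{eq:split}.
\end{proposition}

\begin{proof}
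Let $\calT_r$ consist of the members of $\calT$ that are invariant under some $r$-dimensional linear space. It is empty for $r>\operatorname{rank}\Pi$. Let $r\geq0$ be the largest integer with $\sup_{\calT_r}\sV=\sC$. Choose $S_j\in\calT_r$, with associated $L_j$, $E_j$, $A_j$, and finitely supported priors $\pi_j$ on $S_j^\perp$, such that
\[
\tr(A_jA_j^*)+\sB(\pi_j)\to\sC .
\]
Orthonormal bases of $E_j$, paired with their images under $A_j$, lie in a compact part of $\bbK$. So we may assume that $L_j$ converges to an $r$-dimensional space $L$, the graph of $A:E\to\R^q$. Put $\sC'=\sC-\tr(AA^*)$. Then $\sB(\pi_j)\to\sC'$, and $\limsup\sV(S_j^\perp)\leq\sC'$ by \eqref{eq:product}. Let
\[
q_j=\max_{(x_0,b_0)\in\operatorname{supp}\pi_j}\pi_j\{\|x-x_0\|\leq1\}.
\]

\emph{Case 1: $q_j$ does not tend to zero.} Translate each problem by a maximizing point, using (T1), and pass to a subsequence. We may assume that $S_j\to S$ and that $\pi_j\to w\pi$ vaguely on $\bbK$, where $w\in(0,1]$ and $\pi$ is a probability measure. Then $S+L=S$, and $\pi$ is carried by $S^\perp$.

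Fix $M$ and $R$ such that $\pi$ does not charge $\{\|x\|=R\}$ or $\{\|x\|=6R\}$. Let $\delta^R$ be the projection of $\delta_\pi$ on the ball of radius $KR^\gamma$ around $0$. Its risk $\mathrm{risk}(\delta^R,s)$ is continuous on $\bbK$. It is at most the risk of $\delta_\pi$ when $\|x\|\leq R$.

In the problem $S_j^\perp$, use $\delta^R$ if $\|\Pi Y\|\leq2R$, and a minimax rule otherwise. Then project the result on the ball of radius $M$ around the estimator $\tilde b$ of \eqref{eq:pilot}. The loss is always at most $(M+\Lambda)^2$, and the last projection does not increase it when $\Lambda\leq M$. If $\|\Pi Z\|<R$, the first branch is taken for $\|x\|\leq R$ and the second for $\|x\|>6R$. Consequently,
\begin{align*}
\sB(\pi_j)\leq{}&\int_{\|x\|\leq R}\mathrm{risk}(\delta^R,s)\,\pi_j(\diff s)+\pi_j\{\|x\|>6R\}\,\sV(S_j^\perp)+\pi_j\{R<\|x\|\leq6R\}\,\E(M+\Lambda)^2\\
&+\E\big[(M+\Lambda)^2;\ \|\Pi Z\|\geq R\big]+4\,\E\big[\Lambda^2;\ \Lambda>M\big].
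\end{align*}
Let $j$, then $R$, then $M$ tend to infinity. We obtain $\sC'\leq w\sB(\pi)+(1-w)\sC'$, so $\sB(\pi)\geq\sC'$. Since $\tr(AA^*)+\sB(\pi)\leq\sV(S)\leq\sC$, this proves \eqref{eq:split}.

\emph{Case 2: $q_j\to0$.} We show that this contradicts the choice of $r$. Choose $\eps_j\to0$ so slowly that $J(\eps_j)q_j\to0$. Cover the support of $\pi_j$ by connected subsets of $S_j$ as in (T3). Call a support point $(x,b)$ \emph{good} if some covering set contains both it and a support point $(x',b')$ with $\|x'-x\|>1$. The other support points have total mass at most $J(\eps_j)q_j\to0$.

We claim that if the points $s_j$ are good and $S_j-s_j\to S$ along a subsequence, then $S\in\calT_{r+1}$. Fix $t\in(0,1)$. By connectedness, the covering set of $s_j$ contains a point $s_j'$ such that the $E_j^\perp$-component of $x_j'-x_j$ has norm $t$. Adding an element of $L_j$ to $s_j'$ does not change $S_j-s_j'$, so we may assume that $s_j'\in S_j^\perp$. A subsequence of $s_j'-s_j\in\bbK$ then converges to some $v_t=(x_t,b_t)$, with $x_t\perp E$ and $\|x_t\|=t$. Since $\varrho(S_j-s_j,S_j-s_j')\leq\eps_j$, we get $S-v_t=S$.

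The set $G=\{v:S+v=S\}$ is a closed group contained in $\bbK$. It contains $L$ and every $v_t$. Along a sequence $t\to0$, the elements $\lfloor1/t\rfloor v_t$ of $G$ converge to some $v=(x,b)$ with $x\perp E$ and $\|x\|=1$. Along the same sequence, $\lfloor u/t\rfloor v_t\to uv$ for every real $u$. Thus $G\supset L\oplus\R v$, which proves the claim.

Now fix $c\in(0,1)$ and $\eps>0$. Observing $Y$ is equivalent to observing $Y_1=\sqrt{1-c^2}\,x+Z_1$ and $Y_2=cx+Z_2$ with independent noises. Apply Lemma~\ref{lem:local} to the experiment $Y_2$ on $S_j^\perp$, with $\Delta=\|x-x'\|$, $v_s=2\Pi x$, and $V=2\Pi Y_1/\sqrt{1-c^2}$. For some $\rho$ and $k$ independent of $j$,
\[
\sB(\pi_j)\leq\eps+\int W_j(s)\,\pi_j(\diff s).
\]
Here $W_j(s)$ is the supremum of $\sV_c(F)$ over sets $F\subset S_j^\perp$ of at most $k$ points within $\Delta$-distance $\rho$ of $s$. We have $W_j\leq K^2\rho^{2\gamma}$. So there are good points $s_j$ and such sets $F_j$ with $\sC'\leq\eps+\liminf\sV_c(F_j)$.

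Pass to a subsequence with $S_j-s_j\to S\in\calT_{r+1}$ and $F_j-s_j\to F\subset S^\perp$. The minimax risk on $k$ points is continuous in the points. Hence, by \eqref{eq:product} and (T2),
\[
\sC\leq\eps+\tr(AA^*)+\sV_c(S^\perp)\leq\eps+\sV_c(S)\leq\eps+c^{-2\gamma}\sup_{\calT_{r+1}}\sV .
\]
Letting $\eps\to0$ and $c\to1$ contradicts the maximality of $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Given a finite limit problem, pass to a subsequence along which $S_{n,\theta_{n,1}}$ converges and the limits $b_i=\lim n^\alpha\{\psi(\theta_{n,i})-\psi(\theta_{n,1})\}$ exist. At small scales the Riemannian and Euclidean distances have ratio tending to one. Moreover, a Euclidean average of the points $\psi(\theta_{n,i})$ lies within $O(n^{-2\alpha})$ of $\Psi$. Hence $\varphi(\beta)=\min_{a\in\R^q}\sum_i\beta_i|a-b_i|^2$.

The value of the limit problem is therefore the minimax risk of a finite subset of a tangent problem. Conversely, by Lemma~\ref{lem:tame}, every such subset containing $0$ arises in this way. So the constant in Theorem~\ref{thm:minimax} is the supremum of $\sV$ over tangent problems, and Proposition~\ref{prop:split} applies.
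\end{proof}

\section{Proofs of Proposition~\ref{prop:mle} and Theorem~\ref{thm:mle}}
\label{app:mle}

\begin{proof}[Proof of Proposition~\ref{prop:mle}]
Let $h(\theta_n,\theta_0)\to0$, and work under $\P_{\theta_n}$.

We first prove consistency. Lemma~\ref{lem:ellipsoid} and a finite cover show that $\sup_\theta r_\theta\in\bbH$. By pointwise continuity, for any $\eps>0$ there are finitely many $g_j\in\bbH$ such that each $\theta$ has a $j$ with $r_\theta\leq g_j$ and $\|g_j-r_\theta\|\leq\eps$. Also $\P_n(g_j/r_{\theta_n})=\langle g_j,r_{\theta_n}\rangle+o_\P(1)$. The inequality $\log t\leq2(\sqrt t-1)$ gives
\[
1\leq\P_n(r_{\hat\theta_n}/r_{\theta_n})\leq\langle r_{\hat\theta_n},r_{\theta_n}\rangle+\eps+o_\P(1).
\]
Thus $h(\hat\theta_n,\theta_n)\to0$ in probability, and $\hat\theta_n\in\Theta_0$ with probability tending to one.

Next we use a likelihood inequality of the type in \cite{gassiat2002}. Put $t=\|a_{\hat\theta_n}-a_{\theta_n}\|$ and $\xi_n=\mathsf c\sqrt w/p_{\theta_n}$. We may assume that $t>0$, and $t$ is at most a constant $t_0$. By Lemma~\ref{lem:ellipsoid}, $p_{\hat\theta_n}/p_{\theta_n}=1+ts$, where $s=\langle\xi_n,z\rangle$, $|z|\leq1$, and $\P_{\theta_n}s=0$. Since $\log(1+u)\leq u-(u^2\wedge1)/4$ and $\P_n\log(1+ts)\geq0$,
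\[
\tfrac14\,t\,\P_n(s^2\wedge t_0^{-2})\leq\P_ns\leq|(\P_n-\P_{\theta_n})\xi_n| .
\]
We have $\P_{\theta_n}|\xi_n|^2\leq\sum_i\|c_i\|^2$. Symmetrization and the contraction inequality \cite{vdvw1996} therefore give $(\P_n-\P_{\theta_n})(s^2\wedge t_0^{-2})=O_\P(n^{-1/2})$, uniformly in $|z|\leq1$.

Furthermore, $s=\sigma\sqrt w/p_{\theta_n}$ with $\sigma\in\bbD_0$. The function $(\sigma,\theta)\mapsto\P_\theta\{(\sigma^2w/p_\theta^2)\wedge t_0^{-2}\}$ is positive and lower semicontinuous on the compact set $\bbD_0\times\Theta_0$. It is thus bounded away from zero. Hence, with probability tending to one,
\[
n\,h(\hat\theta_n,\theta_n)^2\leq K'\sum_iZ_{n,\theta_n}\big(c_i\sqrt w/r_{\theta_n}\big)^2 .
\]
By dominated convergence and the variance bound, replacing $c_i\sqrt w/r_{\theta_n}$ by $c_i\sqrt w/r_{\theta_0}$ changes the sum by $o_\P(1)$. Lemma~\ref{lem:secant}(iv) now gives Definition~\ref{def:fisher}, with $y_i$ a fixed multiple of $c_i\sqrt w/r_{\theta_0}$.
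\end{proof}

Theorem~\ref{thm:mle} rests on the following Gaussian statement. Its last step is a symmetrization for a reversible kernel, a device used in admissibility theory by Eaton \cite{eaton1992}.

\begin{proposition}
\label{prop:bayes}
Let a Gaussian problem $S$ satisfy \eqref{eq:split} with $\sB(\pi)>0$. Let $\sum_i\|y_i\|^2<\infty$, and put $N(Z)=\sum_iZ(y_i)^2$. Then no randomized rule $U$ satisfies, at every $(x,b)\in S$, both
\[
\E|U-b|^2\leq\sC\qquad\text{and}\qquad|U-b|\leq N(Y-x)^{\gamma/2}\ \text{ almost surely}.
\]
\end{proposition}

\begin{proof}
Suppose that $U$ does. Draw $e\sim\calN(0,\tau I_E)$ and $s=(x,b)\sim\pi$ independently, and let the parameter be $(e,Ae)+s$. The Bayes rule is
\[
\delta_\tau=\frac\tau{1+\tau}AY_E+\delta_\pi(Y),
\]
with Bayes risk $\sC-\tr(AA^*)/(1+\tau)$. Hence $\E|U-\delta_\tau|^2\leq\tr(AA^*)/(1+\tau)$. With $\delta_\infty=AY_E+\delta_\pi(Y)$, we also have $\E|\delta_\tau-\delta_\infty|^2=\tr(AA^*)/(1+\tau)$.

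The error of $\delta_\infty$ is
\[
D(s,Z)=AZ_E+\frac{\int(b'-b)\,e^{Z(x'-x)-\|x'-x\|^2/2}\,\pi(\diff s')}{\int e^{Z(x'-x)-\|x'-x\|^2/2}\,\pi(\diff s')}.
\]
It satisfies $|D(s,Z)|\leq N(Z)^{\gamma/2}+|U-\delta_\infty|$, and the law of $(s,Z)$ does not depend on $\tau$. Letting $\tau\to\infty$, we find for $\pi$-almost every $s$ that
\begin{equation}
\label{eq:noise}
|D(s,Z)|\leq N(Z)^{\gamma/2}\quad\text{almost surely}.
\end{equation}

Fix such an $s$. We now send the noise to zero. Let $Q_m$ be the projection on the orthocomplement of the first $m$ vectors of an orthonormal basis. By Fubini's theorem there are deterministic $z_m\in\ker Q_m$, with $\|z_m\|\leq1/m$, such that \eqref{eq:noise} holds almost surely for $Z_m=z_m+Q_mZ$. Both $N(Z_m)$ and the $E$-component of $Z_m$ tend to zero in probability.

For each $y$ we have $e^{Z_m(y)}\to1$ in $L^1$. Because $\bbD$ is compact, for large $m$ we also have $\E e^{Z_m(y)}\leq e^{\|y\|+\|y\|^2/4}$ for all $y\in[0,\infty)\bbD$. Recall that $|b'-b|\leq K\|x'-x\|^\gamma$. Dominated convergence thus applies to both integrals in $D(s,Z_m)$, and \eqref{eq:noise} yields
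\[
\int(b'-b)\,e^{-\|x'-x\|^2/2}\,\pi(\diff s')=0\qquad\text{for $\pi$-almost every }s .
\]
The integrand is bounded. Multiply the $i$th coordinate by $\tanh b_i$, integrate over $s$, and symmetrize:
\[
\iint(b_i'-b_i)(\tanh b_i'-\tanh b_i)\,e^{-\|x'-x\|^2/2}\,\pi(\diff s)\,\pi(\diff s')=0 .
\]
So $b$ is constant $\pi$-almost surely. Then $\sB(\pi)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mle}]
If the conclusion fails, Theorem~\ref{thm:minimax} shows that the normalized maximal risk tends to $\sC$ along a subsequence. Take $S$ as in \eqref{eq:split}. By Lemma~\ref{lem:tame}, there are $\theta_n$ with $S_{n,\theta_n}\to S$ along this same subsequence. We may assume that $\theta_n\to\theta_0$.

The vectors $U_n=n^\alpha\{T_n-\psi(\theta_n)\}$ are tight under $\P_{\theta_n}$. Along a further subsequence, $U_n$ and the process $Z_{n,\theta_n}$ restricted to $r_{\theta_0}^\perp$ converge jointly, in finite-dimensional law, to some $(U,Z)$. The conditional law of $U$ given $Z$ defines a randomized rule.

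Fix $(x,b)\in S$, and choose $\theta_n'$ whose points in $S_{n,\theta_n}$ converge to it. By Lemma~\ref{lem:lan} and Le Cam's third lemma, under $\P_{\theta_n'}$ the pair $(U_n,Z_{n,\theta_n})$ converges to $(U,Y)$. Here $Y=x+Z$, and $U$ is produced from $Y$ by the same rule. Also $n^\alpha\{T_n-\psi(\theta_n')\}=U_n-b+o(1)$. Since $d$ dominates the Euclidean distance, Fatou's lemma gives $\E|U-b|^2\leq\sC$.

Let $(y_i)$ be the sequence attached to $\theta_0$ in Definition~\ref{def:fisher}. It does not depend on $(x,b)$. By Lemma~\ref{lem:lan}, $\sum_iZ_{n,\theta_n'}(y_i)^2$ converges jointly with $U_n$ to $\sum_i\{(Y-x)(\bar y_i)\}^2$, the tail of the sum being controlled by the variance bound. Fisher consistency therefore passes to the limit. This contradicts Proposition~\ref{prop:bayes}, applied with $(\bar y_i)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:smeary}}
\label{app:smeary}

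Put $\gamma=1/(\kappa-1)=2\alpha$. The polynomial $\Phi$ is strictly convex and positive away from $0$. The map $g$ is semialgebraic, homogeneous of degree $\gamma<1$, and smooth away from $0$. Hence $|g(y)-g(y')|\leq K|y-y'|^\gamma$, and $\nabla g$ vanishes at infinity. Both properties are locally uniform in $\Phi$.

\emph{Step 1: expansions.} Let $\xi=\Exp_{\mu_0}^{-1}$, set to zero on the cut locus, and define
\[
m_v=\tfrac12\{d^2(\Exp_{\mu_0}v,\cdot)-d^2(\mu_0,\cdot)\},\qquad e_v=m_v+\langle v,\xi\rangle .
\]
For $|v|\leq\operatorname{diam}\bbM$, these functions are uniformly Lipschitz in $v$ and vanish at $v=0$. Dominated convergence gives $\P_0e_v^2=o(|v|^2)$, and hence $\P_0\xi=0$.

All statements below are uniform over $h(\P,\P_0)\leq\rho/\sqrt n$, for fixed $\rho$. Put $y_\P=\sqrt n\,\P\xi$, which is bounded, and $Y_n=\sqrt n\,\P_n\xi$. Then $Y_n-y_\P$ converges in law to $\calN(0,\Gamma)$.

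Let $v=n^{-\alpha}u$ with $u$ bounded. Then $\P e_v^2=o(n^{-2\alpha})$, and the Cauchy--Schwarz inequality gives
\[
|(\P-\P_0)e_v|\leq h(\P,\P_0)\{2\P e_v^2+2\P_0e_v^2\}^{1/2}=o(n^{-1/2-\alpha}).
\]
The process $u\mapsto n^{1/2+\alpha}(\P_n-\P)e_{n^{-\alpha}u}$ has vanishing variances. Its increments are sub-Gaussian with scale $O(|u-u'|)$. By chaining \cite{vdvw1996}, it tends to zero locally uniformly in probability. Since $\kappa\alpha=1/2+\alpha$, we obtain, locally uniformly in $u$,
\begin{equation}
\label{eq:criterion}
n^{\kappa\alpha}\P m_{n^{-\alpha}u}=\Phi(u)-\langle y_\P,u\rangle+o(1),\qquad
n^{\kappa\alpha}\P_nm_{n^{-\alpha}u}=\Phi(u)-\langle Y_n,u\rangle+o_\P(1).
\end{equation}

Uniqueness of $\mu_0$ and compactness give $\P_0m_v\geq c|v|^\kappa$ whenever $|v|=d(\mu_0,\Exp_{\mu_0}v)$. By the Lipschitz bound and chaining, $t^{-1}\sqrt n\sup_{|v|\leq t}|(\P_n-\P_0)m_v|$ has sub-Gaussian tails, uniformly in $t$. Summing over dyadic shells shows that $n^\alpha d(\hat\mu_n,\mu_0)$ has bounded moments of every order. Similarly, $n^\alpha d(\mu(\P),\mu_0)$ is bounded. The function $\Phi-\langle y,\cdot\rangle$ has the unique minimizer $g(y)$. So \eqref{eq:criterion} gives
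\begin{equation}
\label{eq:means}
n^\alpha\Exp_{\mu_0}^{-1}\mu(\P)=g(y_\P)+o(1),\qquad n^\alpha\Exp_{\mu_0}^{-1}\hat\mu_n=g(Y_n)+o_\P(1).
\end{equation}

\emph{Step 2: proof of (i).} The law with $\P_0$-density $1+n^{-1/2}\langle\Gamma^{-1}y,\xi\rangle$ has $y_\P=y$. Its log-likelihood ratio is $\langle\Gamma^{-1}y,Y_n\rangle-\frac12\langle y,\Gamma^{-1}y\rangle+o_{\P_0}(1)$. As in Step~1 of Appendix~\ref{app:minimax}, the normalized Bayes risk of any finitely supported prior on $y$ converges to its Gaussian counterpart. The supremum of these limits is $\sV(\Phi,\Gamma)$. It is positive because $g$ is not constant.

\emph{Step 3: proof of (ii).} The formula for $\mathcal R(\hat\mu)$ follows from \eqref{eq:means} and uniform integrability. For the strict inequality, take $\bbH=\R^q$ and $S_0=\{(\Gamma^{-1/2}y,g(y)):y\in\R^q\}$. Let $\calT$ be the closure of $\{S_0-s:s\in S_0\}$.

This class is tame. Property (T1) is clear, and (T2) follows from homogeneity. Property (T3) follows as in Lemma~\ref{lem:tame}, because $\dist(z,S_0-s)$ is semialgebraic in $s$. Lower semicontinuity gives $\sup_\calT\sV=\sV(S_0)=\sV(\Phi,\Gamma)$. By Proposition~\ref{prop:split}, some $S\in\calT$ satisfies \eqref{eq:split}, with $A=0$ and $\sB(\pi)=\sV(\Phi,\Gamma)>0$.

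The set $S$ is the graph of a $\gamma$-H\"older function $g_S$ on $\R^q$. This function is a locally uniform limit of recentered copies of $g(\Gamma^{1/2}\cdot)$. By dominated convergence, the plug-in rule $g_S(Y)$ has risk at most $\mathcal R(\hat\mu)$ everywhere. Its error is at most a constant times $|Z|^\gamma$. Proposition~\ref{prop:bayes} thus excludes $\mathcal R(\hat\mu)\leq\sV(\Phi,\Gamma)$.

\emph{Step 4: the correction function.} Fix one shape. Project a minimax rule on the ball of radius $M$ around $g(Y)$. The result has the form $g(Y)+c_0(Y)$ with $|c_0|\leq M$. Its risk exceeds $\sV(\Phi,\Gamma)$ by at most $4\E[|g(Y)-g(y)|^2;\ |g(Y)-g(y)|>M]$, which is uniformly small for large $M$.

Let $c_1$ be the convolution of $c_0$ with $\calN(0,\sigma^2\Gamma)$. Let $Y'$ be $Y$ plus independent noise of that law. By Jensen's inequality, the risk of $g(Y)+c_1(Y)$ is at most that of $g(Y)+c_0(Y')$. Replacing $g(Y)$ by $g(Y')$ costs $O(\sigma^\gamma)$. The density of $Y'-y$ converges to that of $Y-y$ in polynomially weighted $L^1$ as $\sigma\to0$. So for suitable $M$ and $\sigma$, the bounded Lipschitz correction $c_1$ has maximal risk strictly less than $\sV(\Phi,\Gamma)+\eps$.

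This strict inequality persists for nearby shapes, with the same $c_1$. Indeed, $\sV(\Phi,\Gamma)$ is lower semicontinuous. Moreover, $g(y+z)-g(y)$ is continuous in $(\Phi,z)$ uniformly in $y$, because $\nabla g$ vanishes at infinity. Hence the maximal risk is continuous in the shape.

Combine finitely many such corrections by a continuous, compactly supported partition of unity on $\calA$, and then average over the orthogonal group. By convexity of the loss, we obtain a bounded, continuous, orthogonally equivariant function $c$ with
\begin{equation}
\label{eq:correction}
\sup_y\E|g(Y)+c(\Phi,\Gamma,Y)-g(y)|^2\leq\sV(\Phi,\Gamma)+\eps\qquad\text{for all }(\Phi,\Gamma)\in\calA .
\end{equation}

\emph{Step 5: proof of (iii).} By equivariance, \eqref{eq:onestep} does not depend on the frame. We may therefore identify the tangent spaces at $\hat\mu_n$ and $\mu_0$ by parallel transport. Put $u_n=g(Y_n)$. By \eqref{eq:criterion} and \eqref{eq:means}, the function \eqref{eq:fit} equals
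\[
\Phi(u_n+u)-\Phi(u_n)-\langle Y_n,u\rangle+o_\P(1),
\]
uniformly on the unit ball. The parts of degree $\kappa$ and $\kappa-1$ of this polynomial are $\Phi$ and $\langle u_n,\nabla\Phi\rangle$. The map $v\mapsto\langle v,\nabla\Phi\rangle$ is injective, since $\langle v,\nabla\Phi(v)\rangle=\kappa\Phi(v)$. Hence
\[
\hat\Phi=\Phi+o_\P(1),\qquad\hat u=u_n+o_\P(1),\qquad\nabla\hat\Phi(\hat u)=Y_n+o_\P(1).
\]
The logarithmic map is bounded, and continuous off the cut locus, so $\hat\Gamma=\Gamma+o_\P(1)$. Therefore
\[
n^\alpha\Exp_{\mu_0}^{-1}\tilde\mu_n=g(Y_n)+c(\Phi,\Gamma,Y_n)+o_\P(1).
\]
The normalized squared error is uniformly integrable because $c$ is bounded. Now \eqref{eq:correction} gives (iii). \qed

\section{Proof of Theorem~\ref{thm:mixture}}
\label{app:mixture}

Let $\theta$ list the weights and atoms, and identify $\nu$ with its first $2k-1$ moments, which determine it. Then $\Psi$ is compact and semialgebraic, and $W_1$ is continuous and semialgebraic. Theorem~\ref{thm:minimax} applies with $\ell=1$. The minimax risk is of order $n^{-1/(4k-2)}$ \cite{heinrich2018,wu2020}, so $\alpha=1/(4k-2)$. It remains to identify the finite limit problems.

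Put $j=2k-1$ and $\delta=n^{-\alpha}$, so that $\delta^j=n^{-1/2}$. The monic Hermite polynomials satisfy $\P_\nu H_l=m_l(\nu)$. By the Cauchy--Schwarz inequality, two mixtures at Hellinger distance $O(n^{-1/2})$ have mixing moments that differ by $O(\delta^j)$, for each fixed order.

\emph{Step 1: hard pairs form one cluster.} Consider such a pair $\nu,\nu'$ with $W_1(\nu,\nu')\geq c\delta$. Let $f$ be the difference of their distribution functions. Then $|f|\leq1$, $\int|f|\geq c\delta$, and $f$ has at most $2k-2$ sign changes. Let $Q$ be the monic polynomial with one root at each sign change. Integration by parts gives
\begin{equation}
\label{eq:signs}
\int|fQ|=\Big|\int fQ\Big|=O(\delta^{2k-1}).
\end{equation}
For a small $c'>0$, at least half of $\int|f|$ comes from points at distance at least $c'\delta$ from all roots. One such point $t_n$ has $|Q(t_n)|=O(\delta^{2k-2})$. For large $n$, it follows that $Q$ has exactly $2k-2$ roots, all within $O(\delta)$ of $t_n$.

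The pair therefore has $2k$ distinct atoms, and all but the two extreme ones are roots of $Q$. Between an extreme atom and its neighbor, $|f|$ equals the mass of that extreme atom. Rescale by $t\mapsto(t-t_n)/\delta$. By \eqref{eq:signs}, the rescaled measures have bounded absolute moments of order $2k-1$. Along a subsequence they converge in $W_1$, together with their first $2k-2$ moments.

The two limits are distinct. They share these moments, because the rescaled moments of order $l$ differ by $O(\delta^{j-l})$. A law with at most $k-1$ atoms is determined among all laws by its first $2k-2$ moments, as one sees by integrating the square of a polynomial that vanishes on its atoms. So both limits have exactly $k$ atoms. No rescaled atom escapes to infinity, and all rescaled moments converge.

\emph{Step 2: upper bound.} Take a finite limit problem, and assume along a subsequence that all ratios $W_1/\delta$ converge. If all limits vanish, its value is zero. Otherwise, the pairs with positive limit form a complete multipartite graph, which is connected. Step~1 then applies with one common center $t_n$, which we may assume converges to some $t$.

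The rescaled mixing distributions converge to $k$-atomic laws $\nu_i$ that share their first $2k-2$ moments. Projecting an action on the convex hull of all the atoms does not increase any of the $W_1$ distances. Hence $\varphi(\beta)=\inf_a\sum_i\beta_iW_1(a,\nu_i)$.

Let $r$ be the root density of $\calN(t,1)$, and let $e=H_j(\cdot-t)\,r/\sqrt{j!}$, a unit vector. Then
\[
\sqrt{j!}\,\langle x_i,e\rangle=\lim\sqrt n\,(\P_{\theta_{n,i}}-\P_{\theta_{n,1}})H_j(\cdot-t_n)=m_j(\nu_i)-m_j(\nu_1).
\]
Keeping only $Y(e)$ cannot decrease a Bayes risk. So the value of the problem is at most $\sC_k$.

\emph{Step 3: lower bound.} Take any family $(\nu_i)$ admitted in \eqref{eq:mixture} and shrink it by the factor $\delta$. The resulting measures are supported in $[-1,1]$ for large $n$. A Taylor expansion of the Gaussian kernel gives
\[
x_i=\{m_j(\nu_i)-m_j(\nu_1)\}\,H_j\,r/j!\,,
\]
where $r$ is the standard normal root density. In this limit problem $Y(e)$, with $t=0$, is sufficient. Its Bayes risks are therefore exactly the integrals in \eqref{eq:mixture}. Hence $\sC=\sC_k$. \qed

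\end{document}
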